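\documentclass[11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,xspace}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ProblemName}[1]{\textsf{#1}}
\newcommand{\MF}{\ProblemName{Max-Flow}\xspace}
\newcommand{\SSMF}{\ProblemName{Single-Source Max-Flow}\xspace}
\newcommand{\APMF}{\ProblemName{All-Pairs Max-Flow}\xspace}
\newcommand{\STMF}{\ProblemName{ST-Max-Flow}\xspace}
\newcommand{\TSUM}{\ProblemName{3SUM}\xspace}
\newcommand{\ET}{\ProblemName{Exact Triangle}\xspace}
\newcommand{\ZC}{\ProblemName{Zero-Weight $k$-Clique}\xspace}
\newcommand{\tO}{\tilde O}
\newcommand{\card}[1]{\lvert#1\rvert}
\DeclareMathOperator{\val}{val}

\title{Supercubic Conditional Lower Bounds for All-Pairs Max-Flow}
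\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \APMF problem asks for the maximum flow value between all pairs of nodes of
a directed graph with $n$ nodes, $m$ edges and polynomially bounded capacities.
Treating each pair separately takes time $n^2m^{1+o(1)}$. Against general
algorithms, the known conditional lower bounds are the cubic bound of
Krauthgamer and Trabelsi [ICALP 2017] and a reduction from $4$-Clique, which is
also cubic if the matrix multiplication exponent $\omega$ equals $2$.

We give the first evidence that the problem is supercubic whatever the value of
$\omega$. We prove that an $O(n^{7/2-\varepsilon})$-time algorithm for \APMF
solves \TSUM on $N$ numbers in time $O(N^{2-\varepsilon/2+\delta})$ for every
$\delta>0$. The threshold $7/2$ is also the exponent of Trabelsi's
nondeterministic algorithm when $\omega=2$. Since \TSUM is now known to be truly
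subquadratic, the rate of the reduction matters: if $\sigma$ is the exponent of
\TSUM, then the exponent of \APMF is at least $2\sigma-1/2$, which exceeds $3$
unless $\sigma\le 7/4$.

The same construction gives the threshold $n^{5/2}$ for a single source, from
\ET, and the threshold $\card S\card T\sqrt{mn}$ for sources $S$ and sinks $T$
at every edge density, from \ZC. For sparse graphs we derive the cubic bound
from the satisfiability of arbitrary linear-depth circuits, a much weaker
assumption than the original one.
\end{abstract}

\section{Introduction}

In the \MF problem we are given a directed graph with $n$ nodes, $m$ edges and
integer capacities, together with two nodes $s$ and $t$, and we seek the largest
value $\lambda(s,t)$ of a flow from $s$ to $t$. By the theorem of Ford and
Fulkerson~\cite{FF56}, this is also the smallest capacity of an $st$-cut. For
polynomially bounded capacities the problem can be solved in time
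$m^{1+o(1)}$~\cite{CKL22}, so its exponent is settled.

Much less is understood when many pairs are queried in one graph. In undirected
graphs all the values fit in a Gomory--Hu tree~\cite{GH61}, which can itself be
built in almost-linear time~\cite{ALPS23}. Directed graphs have no such tree,
and the exponents of the following problems are open.

\begin{definition}[\STMF]
The input is a directed edge-capacitated graph and two sets $S,T$ of nodes. The
output is $\lambda(s,t)$ for all distinct $s\in S$ and $t\in T$.
\end{definition}

\begin{definition}[\APMF and \SSMF]
\APMF is the case of \STMF in which $S$ and $T$ both contain all the nodes.
\SSMF is the case in which $S$ is one node and $T$ contains all the nodes.
\end{definition}

Throughout, algorithms may be randomized, with bounded error. Saying that a
problem is solved in a certain time means that this holds, for every constant
$c$, on integer capacities at most $n^c$; the hidden constant may depend on $c$.
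Hypothetical running times are assumed to be at least the size of the input and
the output.

\subsection{Prior Work}

\begin{table}[t]
\centering
\begin{tabular}{l l l l l}
\hline\hline
Problem & Density & Threshold & Reduction from & Reference\\
\hline
Single-Source & sparse & $n^2$ & MAX-CNF-SAT & \cite{AVY15}\\
All-Pairs & sparse & $n^3$ & MAX-CNF-SAT & \cite{KT18}\\
All-Pairs & dense & $n^{\omega(1,2,1)}$ & $4$-Clique & \cite{AGI19}\\
\hline
All-Pairs & dense & $n^{7/2}$ & \TSUM & Theorem~\ref{thm:ap}\\
Single-Source & dense & $n^{5/2}$ & \ET & Theorem~\ref{thm:ss}\\
All-Pairs & any & $n^{5/2}\sqrt m$ & \ZC & Theorem~\ref{thm:st}\\
All-Pairs & sparse & $n^3$ & linear-depth Circuit-SAT & Theorem~\ref{thm:sat}\\
\hline\hline
\end{tabular}
\caption{Reductions to multiple-pairs \MF in directed graphs that apply to
general algorithms. Beating a threshold by a polynomial factor beats the
textbook algorithm for the problem in the fourth column (for $4$-Clique, the one
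based on matrix multiplication).}
\label{table:bounds}
\end{table}

On the algorithmic side, {\L}\k{a}cki, Nussbaum, Sankowski and
Wulff-Nilsen~\cite{LNSW12} solved \SSMF in planar graphs in near-linear time,
and conjectured that in general graphs, too, all pairs cost less than $n^2$
separate computations. Unit capacities can be handled in time
$O(m^\omega)$~\cite{CLL13}. For general capacities, Trabelsi~\cite{Tra26},
extending~\cite{Tra25}, gave a \emph{nondeterministic} algorithm for \APMF that
runs in time $O(n^{3.614})$, and in time $n^{7/2+o(1)}$ if $\omega=2$.

Table~\ref{table:bounds} lists the hardness results. Abboud, Vassilevska
Williams and Yu~\cite{AVY15} proved a quadratic bound for a single source.
Krauthgamer and Trabelsi~\cite{KT18}, whose paper is our starting point, proved
the bound $(\card S\card T n)^{1-o(1)}$ for graphs with $O(n)$ edges. This is
tight for sparse graphs, but it does not grow with $m$. For dense graphs, Abboud
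et al.~\cite{AGI19} reduced $4$-Clique to \APMF; see~\cite{HLSW23} for undirected
vertex connectivity. This gives a quartic bound against combinatorial
algorithms. General algorithms, however, detect a $4$-clique in time
$n^{\omega(1,2,1)+o(1)}$~\cite{EG04}, where $\omega(1,2,1)\le\omega+1$ is the
exponent of multiplying an $n\times n^2$ matrix by an $n^2\times n$ matrix. This
exponent is at most $13/4$ by the recently announced bound
$\omega\le 9/4$~\cite{OAI26a}, and it is $3$ if $\omega=2$. Thus nothing known
spoke against solving \APMF in the time of one such matrix product.

We reduce from three standard problems, in which all numbers are integers of
absolute value $N^{O(1)}$. In \TSUM we are given three sets of $N$ numbers, and
must decide whether three numbers, one from each set, sum to zero. In \ZC we are
given a complete $k$-partite graph with $N$ nodes per part and with edge
weights, and must decide whether some $k$-clique has total weight zero. \ET is
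the case $k=3$.

The status of these problems changed in 2026. Alman and Vassilevska
Williams~\cite{AV26} refuted the hypotheses that the textbook exponents $2$, $k$
and $3$ are optimal, and further improvements followed (for
example~\cite{Maj26}). The true exponents are unknown. A refutation of the
Exponential Time Hypothesis, and hence of SETH, has also been
announced~\cite{OAI26b}. It concerns formulas of bounded width, whereas the
reduction of~\cite{KT18} applies to unrestricted CNF formulas as well. In view
of these developments, we state our results as unconditional reductions with
explicit rates.

\subsection{Our Contribution}

\paragraph*{Dense Networks}
Our main theorem raises the threshold for \APMF to $n^{7/2}$.

\begin{theorem}\label{thm:ap}
If \APMF can be solved in time $O(n^{7/2-\varepsilon})$ for some
$\varepsilon>0$, then \TSUM can be solved in time
$O(N^{2-\varepsilon/2+\delta})$ for every $\delta>0$.
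\end{theorem}

Equivalently, the exponent of \APMF is at least $2\sigma-1/2$, where $\sigma$ is
the exponent of \TSUM. An algorithm that matches the cubic bound of~\cite{KT18}
would give $\sigma\le7/4$, and one that matches the $4$-Clique bound would give
$\sigma\le 15/8$. We know of no \TSUM algorithm that reaches either value.

Saranurak and Wang~\cite{SW26} showed that \APMF reduces to maintaining one
exact maximum flow value under $O(n^2)$ edge insertions in a graph with $n+2$
nodes. Theorem~\ref{thm:ap} therefore holds also for the total time of
incremental exact \MF.

For a single source the threshold is smaller by a factor of $n$.

\begin{theorem}\label{thm:ss}
If \SSMF can be solved in time $O(n^{5/2-\varepsilon})$ for some
$\varepsilon>0$, then \ET can be solved in time
$O(N^{3-2\varepsilon/3+\delta})$ for every $\delta>0$.
\end{theorem}

\paragraph*{Networks of Arbitrary Density}
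The next theorem gives the threshold $\card S\card T\sqrt{mn}$ for all set sizes
and all densities. For all pairs this is $n^{5/2}\sqrt m$, which is supercubic
as soon as $m\ge n^{1+\Omega(1)}$.

\begin{theorem}\label{thm:st}
Fix $c_1,c_2\in[0,1]$ and $\mu\in[1,2]$, and let $E=c_1+c_2+(1+\mu)/2$. Suppose
that \STMF with $\card S\le n^{c_1}$, $\card T\le n^{c_2}$ and $m=O(n^\mu)$ can
be solved in time $O(n^{E(1-\varepsilon)})$ for some $\varepsilon>0$. Then for
every $\delta>0$ there are arbitrarily large $k$ for which \ZC can be solved in
time $O(N^{k(1-\varepsilon+\delta)})$.
\end{theorem}

\paragraph*{Sparse Networks}
For $m=O(n)$ the threshold is that of~\cite{KT18}, and here the first step of
our construction replaces CNF formulas by general circuits of linear depth.
Hardness assumptions of this kind were introduced by Abboud, Hansen, Vassilevska
Williams and Williams~\cite{AHVW16}.

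\begin{theorem}\label{thm:sat}
Under the supposition of Theorem~\ref{thm:st} with $\mu=1$, the following holds
for $\delta=\varepsilon/7$ and every constant $c$. Satisfiability of fan-in-two
circuits with $n'$ inputs, size $2^{\delta n'}$ and depth $cn'$ can be decided in
time $O(2^{(1-\delta)n'})$.
\end{theorem}

\paragraph*{Limitations}
Because of~\cite{AV26}, Theorems~\ref{thm:ap}--\ref{thm:st} do not give lower
bounds at the thresholds themselves. They give lower bounds that fall short of
the thresholds in proportion to the savings possible for the three source
problems. Our capacities are $n^{O(1)}$, whereas those of~\cite{KT18} are at most
$n$, and we prove nothing for unit capacities or for node capacities.

\paragraph*{Techniques and Connection to the Dominance Product}
In~\cite{KT18}, a pair $(s,t)$ tests about $n$ candidate solutions, each with
nodes of its own. We let one minimum cut test $n^{3/2}$ candidates. The edges of
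the network store an $n\times n$ table. The pair $(s,t)$ divides the rows and the
columns into $\sqrt n$ classes of size $\sqrt n$, and the cut searches all the
entries whose row and column have the same class. The division changes from pair
to pair. The same balance underlies Matou\v{s}ek's algorithm for the dominance
product~\cite{Mat91} and Trabelsi's verifier~\cite{Tra26}, which is why the
exponent $7/2$ appears both there and here.

The obstacle is that cut functions are submodular. A cut can select a
\emph{prefix} of the classes, but a single class is a difference of two prefixes,
and taking this difference calls for negative capacities. We add a large constant
to all the capacities in question. On the cuts that matter, the resulting error
is a linear function, and edges at the terminals cancel it exactly
(Claim~\ref{clm:layout}). This is the main new step.

The other ingredients have known origins. The correspondence between cuts and
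quadratic polynomials is classical~\cite{PR75}; our auxiliary variables
follow~\cite{KZ04} and our chain follows~\cite{Ish03}. Simulating circuits by
flows goes back to~\cite{GSS82}. Our hashing follows the reductions from \TSUM
and \ET to triangle listing~\cite{Pat10,KPP16,VX20}. Those reductions list the
false positives of the hash function and discard them. We have far more false
positives than output values, so the network has to discard them by itself.

\section{Reduction to Multiple-Pairs \ProblemName{Max-Flow} from Circuits}
\label{sec:circuits}

This section sets up a language for describing networks, and uses it to prove
Theorem~\ref{thm:sat}.

Let $N$ be a reference parameter. The notation $\tO$ hides factors
polylogarithmic in $N$, and an integer is \emph{short} if its absolute value is
$N^{O(1)}$. We write $[p]=\{1,\dots,p\}$. A \emph{circuit} consists of input bits
and two-input AND gates, and any wire may be negated. Input bits count as gates
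of depth $0$. All our circuits have size $N^{O(1)}$ and depth $O(\log N)$, so any
constant number of them can be composed. Circuits of size $\tO(1)$ can add,
multiply and compare short integers.

A \emph{cut polynomial} is a polynomial of degree at most $2$ in $0/1$ variables,
with short coefficients, in which every product of two distinct variables has a
nonpositive coefficient. We write $\|F\|$ for the sum of the absolute values of
the coefficients of $F$.

\begin{definition}
A \emph{gadget} is a circuit together with a cut polynomial $F$. Some variables of
$F$ are \emph{controls}, each attached to a (possibly negated) wire of the
circuit, and the others are \emph{free}. The \emph{value} of the gadget on an
input of the circuit is the minimum of $F$ over the free variables, when every
control equals its wire. The \emph{size} of the gadget is its number of gates and
variables, and its \emph{length} is the number of monomials of $F$.
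\end{definition}

Gadgets with a common input and disjoint free variables can be added, and then
their values add. We may also feed a gadget with the output of another circuit.
Every gadget below can be written down in time near-linear in its size plus its
length.

\begin{lemma}\label{lem:network}
Consider a gadget of size $Z$ and length $Y$, and disjoint sets $S,T$. Suppose
that every $s\in S$ has a string of $\ell_1$ bits, every $t\in T$ has a string of
$\ell_2$ bits, and the gadget has $\ell_1+\ell_2$ input bits. Let $\val(s,t)$ be
its value on the concatenation of the two strings. Then one can construct an
integer $K$ and a network whose nodes include $S\cup T$, such that
\[
\lambda(s,t)=K+\val(s,t)\qquad\text{for all } s\in S,\ t\in T.
\]
The network has $O(Z+\card S+\card T)$ nodes,
$O(Z+Y+\card S(\ell_1+1)+\card T(\ell_2+1))$ edges and short capacities, and is
built in time near-linear in its size.
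\end{lemma}

\begin{proof}
We first absorb the circuit into the polynomial. Each gate receives a positive
integer weight $w$, fixed below, and a few new variables. Each new variable has
an \emph{intended value} and a \emph{term}.
\begin{itemize}
\item An input bit has two variables, intended to equal the bit and its
negation. If the bit belongs to the string of $s$, each such variable $g$ has the
term $wg$, and we \emph{force} the variable whose intended value is $1$ to be $1$.
If the bit belongs to the string of $t$, each has the term $-wg$, and we force the
variable whose intended value is $0$ to be $0$.
\item An AND gate has eight variables. Let $a$ be a variable intended to equal
the first argument of the gate or its negation (two choices), let $a'$ be the same
for the second argument, and let $\theta\in\{1,3\}$. For each of the eight choices
there is a variable $g$ with the term
\[
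w\,g\,(\theta-2a-2a').
\]
It is intended to equal $a\vee a'$ if $\theta=1$, and $a\wedge a'$ if $\theta=3$.
The output of the gate and its negation are both among these eight variables.
\end{itemize}
Replace every control of $F$ by the variable that represents its wire, and let
$\Phi$ be $F$ plus all the terms. All products of distinct variables in $\Phi$
have nonpositive coefficients.

The weights are chosen in order of decreasing depth. Consider the monomials, in
$F$ and in the terms of deeper gates, that contain a variable of a given gate. The
weight of that gate is one more than the total absolute value of their
coefficients. Let $W_j$ be the total weight of the gates of depth at least $j$.
The quadratic monomials in the terms of a gate of weight $w$ have total absolute
coefficient $32w$, and each contains one variable of a shallower gate. Hence
$W_j\le 33W_{j+1}+Z+2\|F\|$. The depth is $O(\log N)$, so all weights are short.

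Fix $(s,t)$, and take an assignment that minimizes $\Phi$ subject to the forcing.
We show that every new variable has its intended value. If not, let $g$ be a wrong
variable of least depth, belonging to a gate of weight $w$. It is not forced.
Flipping $g$ lowers its own term by at least $w$. This is clear for an input bit.
For an AND gate it holds because $a$ and $a'$ are correct, and $\theta-2a-2a'$ is
an odd number that is negative exactly when the intended value is $1$. The rest of
$\Phi$ changes by at most $w-1$, which contradicts minimality.

At the intended values, the terms of an input bit sum to $w$ if it belongs to $s$,
and to $-w$ if it belongs to $t$. For an AND gate, $a+a'$ takes the values
$0,1,1,2$ over the four choices of $(a,a')$. Its terms therefore sum to
$(0-1-1-3)w+(0+0+0-1)w=-6w$. So the minimum of $\Phi$ subject to the forcing is
$\val(s,t)$ plus a known constant that does not depend on $(s,t)$.

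We now turn $\Phi$ into a network. Create a node for each variable, and two more
nodes $s_0,t_0$. Identify an assignment with the cut whose source side consists of
$s_0$ and the variables equal to $1$. Rewrite each monomial $-c\,uv$, with $c>0$,
as $c\,u(1-v)-c\,u$, and add an edge $(u,v)$ of capacity $c$. Then collect the
linear monomials. For a monomial $c\,u$, add an edge $(u,t_0)$ of capacity $c$ if
$c>0$, and an edge $(s_0,u)$ of capacity $-c$ if $c<0$. The capacity of each cut
now equals $\Phi$ plus a known constant.

Finally we add $S$ and $T$, using edges whose capacity exceeds the sum of all the
capacities so far. Each $s\in S$ gets such an edge to $s_0$ and to each variable
that it forces to $1$. Each $t\in T$ gets such an edge from $t_0$ and from each
variable that it forces to $0$. No edge enters $S$ or leaves $T$. Hence in an
$st$-cut the nodes of $S\setminus\{s\}$ can be placed on the sink side, and those
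of $T\setminus\{t\}$ on the source side, at no cost. A minimum $st$-cut therefore
cuts none of the heavy edges, and it minimizes $\Phi$ subject to the forcing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Here $E=c_1+c_2+1\le3$. Let $N=2^{n'}$. Following~\cite{KT18}, divide the inputs
into three groups. The first two have $\lfloor c_1n'/E\rfloor$ and
$\lfloor c_2n'/E\rfloor$ inputs, so the third has at most $n'/E+2$. Let $S$ and $T$
be the sets of assignments to the first and the second group, each assignment
serving as its own string. Take one copy of the given circuit for every assignment
to the third group, and let $F$ be minus the sum of their outputs. (Constants can
be produced from a dummy input bit.) The circuit is satisfiable if and only if
$\val(s,t)<0$ for some pair.

For large $n'$, the network of Lemma~\ref{lem:network} has at most
$n=\lceil2^{n'/E+2\delta n'}\rceil$ nodes and edges. After adding isolated nodes
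it is a legal instance with $n$ nodes and capacities $n^{O(1)}$. Solving it takes
time $O(n^{E(1-\varepsilon)})\le O(2^{(1-\varepsilon+6\delta)n'})
=O(2^{(1-\delta)n'})$.
\end{proof}

\section{Reduction to Multiple-Pairs \ProblemName{Max-Flow} from Table Search}
\label{sec:table}

This section proves the lemma from which the other three theorems follow. From
now on $\eta\in(0,1)$ is an arbitrarily small constant. Hidden constants,
including the exponent in the bound on the capacities, may depend on $\eta$.

Let $H$ be a $p\times p$ table whose entries are short integers or the symbol
$\bot$, and let $L,b$ be positive integers with $Lb\le p$. A \emph{query} consists
of $L$ \emph{classes}, each with $b$ left slots and $b$ right slots. A slot is
either empty or holds an \emph{item}, which is an \emph{address} in $[p]$ together
with a short \emph{weight}. A left item $(\alpha,x)$ and a right item $(\beta,y)$
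are \emph{adjacent} if they are in the same class and $H(\alpha,\beta)\ne\bot$.
They form a \emph{match} if, in addition,
\[
x+y+H(\alpha,\beta)=0.
\]
This match is \emph{clean} if
\begin{enumerate}
\item[(i)] no other left item of the query has address $\alpha$, and no other
right item has address $\beta$; and
\item[(ii)] every left item adjacent to $(\beta,y)$ forms a match with it.
\end{enumerate}

\begin{lemma}\label{lem:table}
Given $H$, $L$ and $b$, one can construct a gadget of size $\tO(p^{1+\eta})$ and
length $\tO(p^2)$ whose input is a query. Its value is never positive. It is zero
if the query has no match, and negative if the query has a clean match.
\end{lemma}

We will need to sort. Leighton's Columnsort~\cite{Lei85} sorts $p$ records, for
$p$ a power of two, in four \emph{rounds}. A round divides the positions into fixed
ordered groups and sorts each group, and the group sizes are powers of two and
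$O(p^{2/3})$. Applying it recursively a constant number of times gives $O(1)$
rounds with groups of size $O(p^\eta)$. A group of $r$ records of $O(\log N)$ bits
can be sorted by a circuit of size $\tO(r^2)$ and depth $O(\log N)$, which compares
all pairs, breaking ties by position, and counts to find the ranks~\cite{MP75}.
Altogether, a circuit of size $\tO(p^{1+\eta})$ sorts $p$ such records. For every
round and every two positions $e,e'$ in a group, it also provides a wire that says
whether the record at $e$ moves to $e'$.

Our first claim lets the input decide which free variables are identified.

\begin{claim}\label{clm:keys}
There is a gadget of size and length $\tO(p^{1+\eta})$, with polynomial $R$, whose
input is a short \emph{key} for each of $p$ designated free variables, such that
the following holds when the controls equal their wires. We always have $R\ge0$.
An assignment to the designated variables extends to one with $R=0$ if and only if
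variables with equal keys have equal values.
\end{claim}

\begin{proof}
Let $\kappa$ and $\bar\kappa$ be controls attached to a wire and to its negation.
For free variables $u,v$ and a new free variable $g$, consider the cut polynomial
\[
u-\bar\kappa u+g\,(2-\kappa-u-v).
\]
Its minimum over $g$ is $0$ if $\kappa=0$, and $\min(u,1-v)$ if $\kappa=1$. Add to
it a second copy, with another new variable and with $u,v$ exchanged, and call the
sum a \emph{tie} between $u$ and $v$. A tie is nonnegative, and it can be made zero
exactly when $\kappa=0$ or $u=v$.

By adding variables with an unused key, assume that $p$ is a power of two. The
circuit sorts the keys. The designated variables occupy the positions before the
first round, and we create a free variable for each position after each round. For
all positions $e,e'$ in a common group, tie the variable at $e$ before the round to
the variable at $e'$ after it, using the wire that says whether the record moves
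from $e$ to $e'$. After the last round, tie every two consecutive positions, using
a wire that says whether their keys are equal. Let $R$ be the sum of all these
ties. The ties of the first kind can all vanish exactly when the values travel
with their keys. Equal keys end up consecutive, so the ties of the second kind can
then vanish exactly when equal keys carry equal values.
\end{proof}

The second claim is the core of the construction. Let $M$ be a $p\times p$ matrix
of short integers, of either sign, and write
$M(A,B)=\sum_{u\in A,v\in B}M_{uv}$. Fix positive integers $L,b,h_1,h_2\le p$ with
$Lb\le p$. A \emph{layout} consists of disjoint sets of rows $A_1,\dots,A_L$, each
of size $h_1$, and disjoint sets of columns $B_{ij}$, for $i\in[L]$ and $j\in[b]$,
each of size $h_2$. It is encoded by listing, for each row and each column, the
index of the set that contains it, if there is one.

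\begin{claim}\label{clm:layout}
There is a gadget of size $\tO(p^{1+\eta})$ and length $\tO(p^2)$ whose value on
every layout is
\[
-\max_{I\in[L]}\ \sum_{j=1}^{b}\max\bigl(0,\,M(A_I,B_{Ij})\bigr).
\]
\end{claim}

\begin{proof}
We use free variables $c_0,\dots,c_L$, variables $g_{ij}$ for $i\in[L]$ and
$j\in[b]$, two variables $u^+,u^-$ for each row $u$, and two variables $v^+,v^-$
for each column $v$. Call an assignment to them \emph{feasible} if
\begin{align}
&c_0=1,\qquad c_L=0,\qquad c_i\le g_{ij}\le c_{i-1}\quad\text{for all } i,j,
\label{eq:chain}\\
&(u^+,u^-)=(c_{i-1},c_i)\ \text{ for } u\in A_i,\qquad
(v^+,v^-)=(g_{ij},c_i)\ \text{ for } v\in B_{ij},\label{eq:copy}
\end{align}
and both variables of every row or column outside the layout equal $c_L$.

Condition~\eqref{eq:chain} holds exactly when the nonnegative cut polynomial
\[
(1-c_0)+c_L+\sum_{i,j}\bigl(c_i(1-g_{ij})+g_{ij}(1-c_{i-1})\bigr)
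\]
vanishes. The other conditions say that each row or column variable copies some
$c_i$ or $g_{ij}$. Give the $c_i$ and the $g_{ij}$ distinct fixed keys, let the
circuit give each row or column variable the key of the variable it should copy,
and apply Claim~\ref{clm:keys} to these $O(p)$ variables. The sum of the two
polynomials is a cut polynomial $R'\ge0$. It can be made zero on every feasible
assignment, and it is at least $1$ on every other assignment.

By~\eqref{eq:chain} we have $1=c_0\ge c_1\ge\dots\ge c_L=0$. So the feasible
assignments correspond to the pairs $(I,J)$ with $I\in[L]$ and $J\subseteq[b]$, as
follows. We have $c_i=1$ exactly when $i<I$. We have $g_{ij}=1$ exactly when $i<I$,
or $i=I$ and $j\in J$. By~\eqref{eq:copy}, $u^+-u^-$ is then the indicator of
$A_I$, and $v^+-v^-$ is the indicator of $\bigcup_{j\in J}B_{Ij}$. Therefore
\[
Q_1=-\sum_{u,v}M_{uv}\,(u^+-u^-)(v^+-v^-)
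\]
takes the value $-\sum_{j\in J}M(A_I,B_{Ij})$.

In general $Q_1$ is not a cut polynomial. Let $W=\max_{u,v}\card{M_{uv}}$ and
\[
Q_2=-W\Bigl(\sum_u(u^++u^-)\Bigr)\Bigl(\sum_v(v^++v^-)\Bigr).
\]
Every monomial of $Q_1+Q_2$ has a coefficient of the form $-W\pm M_{uv}\le0$, so
this sum is a cut polynomial. On the feasible assignment $(I,J)$,
\[
\sum_u(u^++u^-)=h_1(2I-1),\qquad
\sum_v(v^++v^-)=h_2\bigl(2b(I-1)+\card J\bigr).
\]
These values do not depend on the layout, and we can cancel $Q_2$ by the
\emph{linear} polynomial
\[
Q_3=Wh_1h_2\sum_{i=1}^{L}(2i-1)
\Bigl(2b(i-1)(c_{i-1}-c_i)+\sum_{j=1}^{b}(g_{ij}-c_i)\Bigr).
\]
Indeed, on the assignment $(I,J)$ the large bracket is $0$ for $i\ne I$, and is
$2b(I-1)+\card J$ for $i=I$. Thus $Q=Q_1+Q_2+Q_3$ is a cut polynomial with
$O(p^2)$ monomials that agrees with $Q_1$ on all feasible assignments.

The polynomial of the gadget is $Q+(\|Q\|+1)R'$. It is positive whenever $R'\ne0$,
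while a feasible assignment with $J=\emptyset$ attains $0$. Its minimum is
therefore the minimum of $-\sum_{j\in J}M(A_I,B_{Ij})$ over all $(I,J)$, as
claimed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:table}]
We will give each adjacent pair the score $1-(x+y+H(\alpha,\beta))^2$, which is $1$
for a match and at most $0$ otherwise.

\emph{Making the addresses distinct.}
Extend $H$ to a $2p\times2p$ table by entries $\bot$. On each side, assign to the
$Lb\le p$ slots distinct \emph{spare} addresses in $[2p]\setminus[p]$. The circuit
empties every slot whose address is shared by another item on the same side. It
then fills every empty slot with an item that has the spare address of the slot
and weight $0$. The new items are adjacent to nothing. So no match is created, and
a clean match remains clean by~(i). Now every slot is full, and the addresses on
each side are distinct. By adding a fixed short number to all weights, and
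subtracting twice that number from the integer entries of $H$, we may assume that
all weights are nonnegative. Fix $h=O(\log N)$ such that their squares are less
than $2^h$.

\emph{The matrix and the layout.}
The rows of $M$, and also its columns, are indexed by the tuples
\[
(\alpha,e,d,d')\in[2p]\times\{0,\dots,h-1\}\times\{0,1\}\times\{0,1\}.
\]
An item $(\alpha,x)$ \emph{occupies} the $h$ tuples $(\alpha,e,d,d')$ in which $d$
is bit number $e$ of $x$ and $d'$ is bit number $e$ of $x^2$. Let $A_i$ consist of
the rows occupied by the left items of class $i$. Let $B_{ij}$ consist of the
columns occupied by the $j$th right item of class $i$. The addresses are distinct,
so this is a layout with $h_1=bh$ and $h_2=h$.

For a tuple $u=(\alpha,e,d,d')$ define the row vector
$\phi(u)=(\mathbf 1_{e=0},\,2^ed,\,2^ed')$. The vectors of the tuples occupied by
$(\alpha,x)$ sum to $(1,x,x^2)$. Let the row $u$ have address $\alpha$ and the
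column $v$ have address $\beta$, and put $z=H(\alpha,\beta)$. Set $M_{uv}=0$ if
$z=\bot$, and otherwise set
\[
M_{uv}=\phi(u)
\begin{pmatrix}1-z^2&-2z&-1\\ -2z&-2&0\\ -1&0&0\end{pmatrix}
\phi(v)^{\mathsf T}.
\]
The matrix $M$ depends on the table but not on the query. If $(\beta,y)$ is the
$j$th right item of class $i$, then by bilinearity
\[
M(A_i,B_{ij})=\sum_{(\alpha,x)\text{ adjacent to }(\beta,y)}
\Bigl(1-\bigl(x+y+H(\alpha,\beta)\bigr)^2\Bigr).
\]
If there is no match, all these sums are at most $0$. If $(\beta,y)$ belongs to a
clean match, its sum is nonempty and all its summands are $1$ by~(ii). Hence the
gadget of Claim~\ref{clm:layout}, applied with $8ph=\tO(p)$ in place of $p$, has
the required value, size and length.

\emph{The circuit.}
It remains to compute the encoding of the layout from the query. To detect shared
addresses, sort the slots by address, compare neighbors, and sort back by slot
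number. To find the item at each address after the replacement, sort the slots
together with one \emph{request} record for each address in $[2p]$, placing a
request after a slot with the same address. Each request copies its predecessor if
that is a slot with the same address. One more sort brings the requests to fixed
positions. Each tuple $(\alpha,e,d,d')$ can now determine its set from the request
for $\alpha$, using $\tO(1)$ gates. In total we use $O(1)$ sorts and $\tO(p)$
further gates, in depth $O(\log N)$.
\end{proof}

\section{Reduction to \ProblemName{All-Pairs Max-Flow} from \ProblemName{3SUM}}
\label{sec:3sum}

Here we prove Theorem~\ref{thm:ap}. We hash by random primes. A nonzero short
integer has $O(\log N)$ prime factors, and $[D,2D]$ contains $\Omega(D/\log D)$
primes. So for every short $q\ge1$ there is $D=O(q\log^2N)$, with $D\ge10q$, such
that a uniformly random prime in $[D,2D]$ divides any fixed nonzero short integer
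with probability at most $1/(10q)$. We call such a random prime a \emph{$q$-prime}.

\begin{proof}[Proof of Theorem~\ref{thm:ap}]
Let $X,Y,Z$ be the three sets, and let $b=\lceil N^{1/4}\rceil$. Independently
choose two $b^2$-primes $P_1,P_2$ and a $b$-prime $P_3$. We build one network for
each residue $\rho$ modulo $P_3$.

\emph{The network for $\rho$.}
For a residue $\alpha$ modulo $P_1$ and a residue $\beta$ modulo $P_2$, let
$H(\alpha,\beta)$ be any $z\in Z$ with
\[
z\equiv-\alpha\pmod{P_1},\qquad z\equiv-\beta\pmod{P_2},\qquad
z\equiv\rho\pmod{P_3},
\]
or $\bot$ if there is none. Pad $H$ with $\bot$ to dimension
$p=\max(P_1,P_2,bP_3)=\tO(b^2)$. The sources are the residues $s$ modulo $P_2$, the
sinks are the residues $t$ modulo $P_1$, and the $L=P_3$ classes are the residues
modulo $P_3$. The query of a pair $(s,t)$ is as follows.
\begin{itemize}
\item Each $x\in X$ with $x\equiv s\pmod{P_2}$ gives a left item of weight $x$, in
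class $x\bmod P_3$, at address $(x+t)\bmod P_1$.
\item Each $y\in Y$ with $y\equiv t\pmod{P_1}$ gives a right item of weight $y$, in
class $(-y-\rho)\bmod P_3$, at address $(y+s)\bmod P_2$.
\end{itemize}
If one side of a class receives more than $b$ items, we keep the $b$ of smallest
weight.

Apart from their addresses, the left slots depend only on $s$. The string of $s$
lists $s$ and, for each left slot, the numbers $x$ and $x\bmod P_1$, or a mark that
the slot is empty. The string of $t$ is symmetric. Both have $\tO(b^2)$ bits, and a
circuit of size $\tO(b^2)$ computes the query from them by modular additions.
Lemmas~\ref{lem:table} and~\ref{lem:network} now give a network with
$n=\tO(b^{2+2\eta})$ nodes, $\tO(b^4)$ edges and capacities $n^{O(1)}$. We merge
parallel edges and solve \APMF in it. We answer yes if $\val(s,t)<0$ for some
$\rho$, $s$ and $t$. The total time is
\[
\tO\bigl(b\cdot b^{(2+2\eta)(7/2-\varepsilon)}\bigr)
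\le\tO\bigl(N^{2-\varepsilon/2+2\eta}\bigr),
\]
which is within the claimed bound for $\eta<\delta/2$.

\emph{Correctness.}
A negative value implies a match, and a match is a triple with $x+y+z=0$. So a yes
answer is always correct. Conversely, fix a solution $x^*+y^*+z^*=0$, and consider
\[
\rho=z^*\bmod P_3,\qquad s=x^*\bmod P_2,\qquad t=y^*\bmod P_1.
\]
Let $X^*$ be the set of $x\in X$ that agree with $x^*$ modulo both $P_2$ and $P_3$.
Define $Z^*$ in the same way from $z^*$, and define $Y^*$ from $y^*$ using $P_1$ and
$P_3$. There are three bad events.
\begin{enumerate}
\item[(a)] One of $X^*,Y^*,Z^*$ has more than $b$ elements. The expected number of
elements of $X^*$ other than $x^*$ is at most $N/(100b^3)\le b/100$, and likewise
for the other two sets. By Markov's inequality, this event has probability at most
$3/100$.
\item[(b)] One of $x^*,y^*,z^*$ agrees with another element of its set modulo both
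$P_1$ and $P_2$. This has probability at most $3N/(100b^4)\le3/100$.
\item[(c)] We have $\card{X^*},\card{Z^*}\le b$, and $P_1$ divides a nonzero number
$x+y^*+z$ with $x\in X^*$ and $z\in Z^*$. These two sets are determined by $P_2$ and
$P_3$, which are independent of $P_1$. So this has probability at most
$b^2/(10b^2)=1/10$.
\end{enumerate}
Suppose that none of them occurs, which happens with probability at least $0.84$.
As (a) does not occur, the items of $x^*$ and $y^*$ are kept. They lie in the same
class, and their addresses are $\alpha^*=-z^*\bmod P_1$ and $\beta^*=-z^*\bmod P_2$.
As (b) does not occur, $H(\alpha^*,\beta^*)=z^*$, so they form a match, and
condition~(i) holds. For condition~(ii), let a left item of weight $x$ be adjacent
to the item of $y^*$, with table entry $z$. Then $x\in X^*$, and the definition of
$H$ gives $z\in Z^*$ and $x+y^*+z\equiv0\pmod{P_1}$. As neither (a) nor (c) occurs,
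$x+y^*+z=0$. The match is therefore clean, and $\val(s,t)<0$.

The error probability of the flow algorithm is made negligible by repeating each
call $O(\log N)$ times and taking majorities.
\end{proof}

\section{Single Source and Arbitrary Density}
\label{sec:cliques}

Theorems~\ref{thm:ss} and~\ref{thm:st} both follow from one consequence of
Lemma~\ref{lem:table}. For $b\times b$ matrices $X,Y,Z$ of short integers, a
\emph{zero triangle} is a triple $(i,j,j')$ with $X_{ij}+Y_{ij'}+Z_{jj'}=0$.

\begin{lemma}\label{lem:triangle}
Given $Z$, one can construct a random gadget of size $\tO(b^{2+2\eta})$ and length
$\tO(b^4)$ whose input is a pair $(X,Y)$ and whose value is never positive. For
every fixed $(X,Y)$, the value is zero if there is no zero triangle, and is negative
with probability at least $2/3$ otherwise.
\end{lemma}

\begin{proof}
Choose a $b$-prime $P$, and independent uniform residues $r_1,\dots,r_b$ modulo $P$.
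The addresses are the pairs in $[b]\times\mathbb Z_P$, so $p=bP=\tO(b^2)$. Set
\[
H\bigl((j,\alpha),(j',\beta)\bigr)=
\begin{cases}
Z_{jj'}&\text{if }\alpha+\beta+Z_{jj'}\equiv0\pmod P,\\
\bot&\text{otherwise.}
\end{cases}
\]
There are $L=b$ classes. In class $i$, the $j$th left item has weight $X_{ij}$ and
address $(j,\,X_{ij}+r_i)$, and the $j'$th right item has weight $Y_{ij'}$ and
address $(j',\,Y_{ij'}-r_i)$. A circuit of size $\tO(b^2)$ computes this query. (To
reduce a number modulo $P$, add the residues of its binary digits' place values in a
balanced tree of modular additions.) Apply Lemma~\ref{lem:table}.

The matches are exactly the zero triangles. Fix one, say $(i,j,j')$. The address of
its left item can be shared only by the $j$th left item of another class, and each
other class does so with probability $1/P$. The same holds on the right. So (i) fails
with probability at most $2b/P\le1/5$. Condition~(ii) fails only if $P$ divides a
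nonzero number $X_{i\ell}+Y_{ij'}+Z_{\ell j'}$ with $\ell\in[b]$, which has
probability at most $1/10$. Hence the match is clean with probability at least
$7/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
Let $b=\lceil N^{1/3}\rceil$. By duplicating nodes, assume that each part has $b^3$
nodes, and divide it into $b^2$ blocks of $b$ nodes. We build one network for each of
the $b^4$ pairs $(J,J')$ of a block of the second part and a block of the third. The
matrix $Z$ holds the weights between $J$ and $J'$. There is one source, with the
empty string. There is one sink for each block $I$ of the first part, and its string
lists the weights $X$ between $I$ and $J$ and the weights $Y$ between $I$ and $J'$.

Lemmas~\ref{lem:triangle} and~\ref{lem:network} give a network with
$\tO(b^{2+2\eta})$ nodes and $\tO(b^4)$ edges. If the graph has no triangle of weight
zero, all values in all networks are zero. Otherwise some value is negative with
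probability at least $2/3$. Solving \SSMF in all the networks, with repetitions as
before, takes time
\[
\tO\bigl(b^4\cdot b^{(2+2\eta)(5/2-\varepsilon)}\bigr)
\le\tO\bigl(N^{3-2\varepsilon/3+2\eta}\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:st}]
Let $\nu$ be a large integer constant, and set $\eta=1/\nu$ and
\[
k_S=\lfloor c_1\nu\rfloor,\qquad k_T=\lfloor c_2\nu\rfloor,\qquad
k_1=\lfloor(\mu-1)\nu/2\rfloor,\qquad k_0=\nu-2k_1.
\]
Let $k=k_S+k_T+k_0+3k_1$. Then $k\ge E\nu-3$. Divide the $k$ parts into six groups,
of $k_S,k_T,k_0,k_1,k_1,k_1$ parts. A $k$-clique is then a sequence $(s,t,d,i,j,j')$
of tuples of nodes, one tuple per group. Each of $i,j,j'$ has $b=N^{k_1}$ possible
values.

Write the weight of this clique as $X_{ij}+Y_{ij'}+Z_{jj'}$, as follows. $Z_{jj'}$ is
the weight of the edges between $j$ and $j'$. $X_{ij}$ is the weight of the edges
with no endpoint in $j'$. $Y_{ij'}$ is the weight of the remaining edges, none of
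which has an endpoint in $j$. The matrix $Z$ is fixed, while $X$ and $Y$ depend on
$(s,t,d)$.

The sources are the tuples $s$ and the sinks are the tuples $t$. Each tuple serves as
its own string, of $O(\log N)$ bits. For fixed $d$, each entry of $X$ and $Y$ is a sum
of $O(1)$ edge weights. Each of these depends on at most two nodes of $(s,t)$, so a
lookup circuit of size $\tO(N^2)$ computes it. Thus a circuit of size $\tO(b^2N^2)$
computes $(X,Y)$. We feed it into the gadget of Lemma~\ref{lem:triangle}, and add up
the resulting gadgets over the $N^{k_0}$ values of $d$. No summand is positive. So all
values $\val(s,t)$ are zero if no clique has weight zero, and otherwise one of them is
negative with probability at least $2/3$.

We have $N^{k_0}b^2=N^\nu$ and $b^{2\eta}\le N$. The sum of the gadgets therefore has
size $\tO(N^{\nu+2})$ and length $\tO(N^{\nu+2k_1})\le\tO(N^{\mu\nu})$. Let
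$n=N^{\nu+3}$. For large $N$, the network of Lemma~\ref{lem:network} has at most $n$
nodes and at most $n^\mu$ edges, and $\card S\le n^{c_1}$ and $\card T\le n^{c_2}$.
After adding isolated nodes, the assumed algorithm solves it in time
$O(N^{(\nu+3)E(1-\varepsilon)})$. Since $E\nu\le k+3$ and $E\le7/2$, this exponent is
at most $k(1-\varepsilon)+14$. For all large $\nu$, this is at most
$k(1-\varepsilon+\delta)$.
\end{proof}

\end{document}
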